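\documentclass[12pt,a4paper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}

\title{Rational Quotients of Smooth Families and Regular Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the rational quotients of the fibres of a smooth projective morphism. We show that their plurigenera are deformation invariant, and that the base is of log general type if they have good minimal models and maximal variation. This extends the theorems of Siu and of Popa--Schnell to uniruled fibres.

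When the base is projective and rationally connected, we prove that the rational quotient of the total space restricts to the rational quotient of every fibre. No conjecture of the minimal model program is assumed.

As an application, we prove Touzet's conjecture for algebraically integrable foliations, in every dimension and codimension: a regular foliation with algebraic leaves on a rationally connected manifold is given by a smooth morphism with rationally connected fibres.
\end{abstract}

\section{Introduction}

A projective manifold is rationally connected if two general points lie on a rational curve. Every projective manifold $X$ has a rational quotient $X\rat R(X)$, constructed by Campana \cite{Cam92} and Koll\'ar--Miyaoka--Mori \cite{KMM92}. Its general fibre is rationally connected and, by the theorem of Graber--Harris--Starr \cite{GHS03}, its base is not uniruled. The same theorem shows that the total space of a fibration is rationally connected when the base and the general fibre are. The converse fails for the fibres, as a pencil of plane cubics shows, but such a pencil has singular members.

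Touzet conjectured that singularities are the only cause of this failure: the leaves of a regular foliation on a rationally connected manifold should be algebraic and rationally connected (see \cite{Dru17}, and \cite{Fig22} for this formulation). The conjecture holds for surfaces \cite{Bru97}, for weak Fano manifolds \cite{Dru17}, and in codimension one on threefolds with nef anticanonical bundle \cite{Fig22}. The preprint \cite{OAI26c} gives a product decomposition when the foliation has a complementary subbundle, and \cite{FMST26} studies an analogue in positive characteristic. The conjecture has two halves, and our subject is the second.

\begin{question}\label{question}
Let $\mathcal F$ be a regular foliation with algebraic leaves on a rationally connected projective manifold. Are the leaves rationally connected?
\end{question}

To our knowledge, this was open in general even for foliations defined by smooth morphisms. One would like to use the hyperbolicity theorems for smooth families \cite{VZ01,VZ02,PS17}. However, they say nothing about uniruled fibres. They do not apply to the rational quotients of the fibres either, since these are not known to fit into a smooth family.

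Our main result overcomes this difficulty.

\begin{thm}(=Theorem \ref{thm:main})
Let $f:X\to Y$ be a smooth fibration between projective manifolds, with $Y$ rationally connected. Then the rational quotient $X\rat R(X)$ restricts to a rational quotient of every fibre of $f$.
\end{thm}

If $X$ is rationally connected, then $R(X)$ is a point, so the fibres are rationally connected. For a foliation as in Question \ref{question}, the space of leaves is a priori only an orbifold. We apply the theorem instead to the two projections of the holonomy groupoid, and obtain a positive answer.

\begin{thm}(=Theorem \ref{thm:touzet})
Let $\mathcal F$ be a regular foliation on a rationally connected projective manifold $X$. Assume that its leaves are algebraic, or merely that one leaf is compact with finite holonomy. Then the leaves are the fibres of a smooth fibration $X\to Y$ onto a projective manifold, and they are rationally connected.
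\end{thm}

We do not prove the first half of the conjecture, that the leaves are always algebraic. The theorem reduces the whole conjecture to finding one compact leaf with finite holonomy.

Our starting point in Section 3 is the recent work of Liu \cite{Liu26}. He shows that a pseudo-effective line bundle contained in a tensor power of $\Omega^1_X$ descends to the rational quotient. Such a bundle has degree zero on the free rational curves of the fibres, so it comes from the base, and the divisors along which this description fails are too degenerate to matter.

This idea allows us to replace the canonical bundles of the quotients by a line bundle of relative forms on the given smooth family. This leads to the following two theorems.

\begin{thm}(=Theorem \ref{thm:plurigenera})
In a smooth family $X\to B$ of projective manifolds, the plurigenera $P_m(R(X_b))$ do not depend on $b\in B$.
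\end{thm}

\begin{thm}(=Theorem \ref{thm:viehweg})
Let $U\to V$ be a smooth family of projective manifolds, with $\dim V>0$. Assume that the rational quotient of the geometric generic fibre has a good minimal model, and that the rational quotients of the fibres have maximal variation. Then $V$ is of log general type.
\end{thm}

For non-uniruled fibres, these are Siu's theorem \cite{Siu02} and Viehweg's hyperbolicity conjecture in the form proved by Popa--Schnell \cite{PS17}. The first proof also uses Takayama's semicontinuity theorem \cite{Tak07}. The second runs the construction of Viehweg--Zuo \cite{VZ02} with forms of degree smaller than the dimension of the fibres. Good minimal models exist for non-uniruled varieties of dimension at most three and for varieties of general type. Their existence in general has been announced in \cite{OAI26a,OAI26b}, which we do not use.

The proof of the main theorem involves a similar descent, along horizontal curves instead of vertical ones. The relative canonical bundle then descends, together with its singular metric, to a space of sections.

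\begin{prop}(=Proposition \ref{prop:sections})
Let $R\to\PP^1$ be a fibration from a projective manifold, with non-uniruled general fibre. If a section passes through a very general point of $R$, then $R$ is birational over $\PP^1$ to a product $T\times\PP^1$.
\end{prop}

The sections that we need come from the invertibility of Seidel's map in quantum homology \cite{Sei97,LMP99,McD00}. Symplectic methods were applied to families over $\PP^1$ by Pieloch \cite{Pie24}, who proved that the total space is uniruled if there is at most one singular fibre, and to the cohomology of families over rationally connected bases by Bai--Pomerleano--Xu \cite{BPX24}. To pass from $\PP^1$ to a general rationally connected base, we use Hanamura's theorem on birational automorphisms \cite{Han88}.

\subsubsection*{Conventions and notation}

\begin{itemize}
\item We work over $\mathbb C$, and manifolds are connected. Line bundles are often written additively.
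\item A \emph{fibration} is a surjective projective morphism with connected fibres. A \emph{smooth family} is a smooth fibration between quasi-projective manifolds.
\item We abbreviate rationally connected, rationally chain connected and pseudo-effective to \emph{RC}, \emph{RCC} and \emph{psef}. A point is RC and is not uniruled.
\item $P_m(Z)$ is the $m$-th plurigenus of a smooth projective model of $Z$.
\item \emph{General} (resp.\ \emph{very general}) means outside a finite (resp.\ countable) union of proper subvarieties. A Zariski open set is \emph{large} if its complement has codimension at least two.
\item A \emph{regular foliation} is a subbundle of $T_X$ closed under the Lie bracket.
\end{itemize}

\section{Preliminaries}

\subsection{Algebraic Geometry}

\subsubsection{Rational Quotients}

We use the following standard facts \cite{Cam92,KMM92,Kol96}. An RC projective manifold is simply connected, it has no nonzero holomorphic forms of positive degree, and any two of its points lie on a rational curve. A projective manifold which is RCC is RC. A flat projective limit of RCC varieties is RCC.

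A \emph{rational quotient} of a projective manifold $X$ is a dominant rational map $q:X\rat Q$ to a non-uniruled projective manifold, such that a resolution of $q$ has RC general fibre. The bundle $K_Q$ is psef by \cite{BDPP13}. A smooth family $X\to B$ has a \emph{relative rational quotient} $X\rat R\to B$. Here $R$ is smooth, $R\to B$ is a fibration, and $X_b\rat R_b$ is a rational quotient for general $b$. See \cite[IV.5]{Kol96} and \cite{GHS03}.

For a rational map $\phi:W\rat T$ and a subset $C\subset W$, let $\phi[C]\subset T$ be the total transform of $C$ under the closed graph of $\phi$.

\begin{lem}\label{lem:chains}
Let $\phi:W\rat T$ be a rational map between projective manifolds. Every morphism $\PP^1\to W$ lifts to the graph of $\phi$. If $C\subset W$ is RCC, then so is $\phi[C]$. If moreover $\phi[C]$ contains a point $\rho$ lying on no rational curve of $T$, then $\phi$ is defined along $C$ and maps it to $\rho$.
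\end{lem}

\begin{proof}
Resolve $\phi$ by blowing up smooth centres. The fibres of such a blow-up are projective spaces. A morphism from $\PP^1$ lifts to it, either as a strict transform or as a section of the projectivized normal bundle. Hence the preimage of an RCC set is RCC, and the first two claims follow by induction. In the last claim $\phi[C]=\{\rho\}$, and Zariski's main theorem applies.
\end{proof}

Suppose that $\phi$ is dominant and $T$ is not uniruled. A very general point of $T$ lies on no rational curve, so the lemma has three consequences.
\begin{itemize}
\item The map $\phi$ is a smooth proper morphism over a dense open subset of $T$.
\item A very general fibre contains every chain of rational curves that meets it.
\item The map $\phi$ factors through any rational quotient of $W$.
\end{itemize}
In particular, the base $R(W)$ of a rational quotient is unique up to birational equivalence. Morphisms from $W$ to abelian varieties also factor through it.

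\subsubsection{Descent of Pseudo-effective Forms}

The next statement follows from Liu's descent theorem \cite[Section 4]{Liu26}. We recall the argument in the case that we need.

\begin{prop}\label{prop:descent}
Let $X$ be a projective manifold, and let $L$ be a psef line bundle with a nonzero morphism $L\to\Omega^p_X$. Then $p\leq\dim R(X)$. If equality holds, then $h^0(X,mL)\leq P_m(R(X))$ for all $m\geq1$.
\end{prop}

\begin{proof}
After blowing up, the rational quotient is a fibration $q:X\to Q$. Put $d=\dim Q$. We claim that the image of $L$ lies generically in $q^*\Omega^p_Q$. This is clear if $d=\dim X$. Otherwise, let $g:\PP^1\to X$ be a general very free curve in a general fibre. Then
\[
g^*\Omega_X^1\simeq \OO^{\oplus d}\oplus\bigoplus_i\OO(-a_i),\qquad a_i>0,
\]
where the trivial part is $g^*q^*\Omega^1_Q$. These curves cover $X$, so $\deg g^*L\geq0$. Hence $g^*L$ maps to the trivial part of $g^*\Omega^p_X$. This proves the claim, and so $p\leq d$.

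If $p=d$, then $L$ embeds in the saturation $q^*K_Q+D$ of $q^*K_Q$ in $\Omega^d_X$. The effective divisor $D$ lies in the critical locus of $q$. Let $P\subset Q$ be a prime divisor. Applying \cite{GHS03} over a general complete intersection curve, we find a component of $q^*P$ of multiplicity one which dominates $P$. The map $q$ is a submersion at its general point, so this component is not in $D$. Now a section of $m(q^*K_Q+D)$ is the pullback of a rational section of $mK_Q$, because $D$ is vertical. By what precedes, this rational section has no pole along any $P$.
\end{proof}

\subsubsection{Birational Automorphisms}

\begin{lem}\label{lem:countable}
Let $T$ be a non-uniruled projective manifold. Let $a:T\to A$ be a morphism to an abelian variety such that every holomorphic $1$-form on $T$ is pulled back from $A$. Then the group $\{g\in\Bir(T):a\circ g=a\}$ is countable. In particular, $\Bir(T)$ is countable if $H^0(T,\Omega^1_T)=0$.
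\end{lem}

\begin{proof}
The statement is birationally invariant. By Hanamura \cite[Section 2]{Han88}, we may choose $T$ so that $\Bir(T)$, with the reduced structure induced by the Hilbert scheme of $T\times T$, is a group scheme whose identity component is the abelian variety $\Aut^0(T)$. It has countably many components. The homomorphism $\Aut^0(T)\to\Alb(T)$ has linear, hence finite, kernel \cite{Lie78}. By hypothesis, $\Alb(T)\to A$ also has finite kernel. So the group in question meets $\Aut^0(T)$ in a finite set.
\end{proof}

\subsection{Positivity and Hodge Theory}

We collect four known results. The first combines \cite{BDPP13} with the positivity of relative canonical bundles \cite{BP08,CP19}.

\begin{thm}\label{thm:relpsef}
If $R\to Y$ is a fibration between projective manifolds whose general fibre is not uniruled, then $K_{R/Y}$ is psef.
\end{thm}

The second combines Kawamata's theorem \cite{Kaw85} with Viehweg's fibre product trick, as in \cite[proof of Theorem 20.1, arXiv version]{PS17}. Maximal variation means that the geometric generic fibre is not birationally defined over an algebraically closed subfield of transcendence degree less than $\dim Y$.

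\begin{thm}\label{thm:product}
Let $R\to Y$ be a fibration between projective manifolds, with $\dim Y>0$ and maximal variation, whose geometric generic fibre has a good minimal model. Let $M$ be a line bundle on $Y$. Then there are $s,m\geq1$ and a smooth projective model $g:R'\to Y$ of the main component of the $s$-fold fibre product of $R$ over $Y$, such that $m(K_{R'/Y}-g^*M)$ has a nonzero section over a large open subset of $Y$.
\end{thm}

Next, let $h:Z\to Y$ be a surjective morphism between projective manifolds. Assume that $h$ is smooth outside a reduced divisor $D\subset Y$, and that $\Pi=h^{-1}(D)$ has simple normal crossings. By generic smoothness, there is a large open set $Y_0$ over which $D$ is smooth and all strata of $\Pi$ are smooth over $D$. We say that $h$ is \emph{log smooth} over $Y_0$. There, $h^*\Omega^1_Y(\log D)$ is a subbundle of $\Omega^1_Z(\log\Pi)$. Let $\Omega^p_{Z/Y}(\log)$ be the $p$-th exterior power of the quotient. Filtering $\Omega^p_Z(\log\Pi)$ by the number of factors coming from $Y$ gives exact sequences
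\begin{equation}\label{eq:koszul}
0\to\Omega^{p-1}_{Z/Y}(\log)\otimes h^*\Omega^1_Y(\log D)\to\mathcal G^p\to\Omega^p_{Z/Y}(\log)\to0.
\end{equation}
Put $E^{p,j}=R^jh_*\Omega^p_{Z/Y}(\log)$ on $Y_0$, and denote the connecting maps by
\[
\theta:E^{p,j}\to E^{p-1,j+1}\otimes\Omega^1_Y(\log D).
\]

\begin{thm}[\cite{Ste77,Zuo00,VZ02}]\label{thm:kernel}
The sheaves $E^{p,j}$ are locally free. If $N\subset E^{p,j}$ is a nonzero coherent subsheaf with $\theta(N)=0$, then $-\det N$ extends to a psef line bundle on $Y$.
\end{thm}

Indeed, the Hodge metric is seminegatively curved on $N$, by Griffiths' formula. The $E^{p,j}$ are the graded pieces of Deligne's extension with residues in $[0,1)$, so their local sections have Hodge norms of at most logarithmic growth. The plurisubharmonic weights on $-\det N$ therefore extend across $D\cap Y_0$, and then across $Y\setminus Y_0$.

\begin{thm}[{\cite[Section 7]{CP19}}]\label{thm:CP}
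Let $D$ be a simple normal crossing divisor on a projective manifold $Y$. If a positive tensor power of $\Omega^1_Y(\log D)$ contains a big line bundle, then $K_Y+D$ is big.
\end{thm}

\subsection{Symplectic Geometry}

Let $P\to S^2$ be a Hamiltonian fibration with closed fibre $F$. Seidel's map is the endomorphism of the quantum homology of $F$ defined by the two-point genus zero Gromov--Witten invariants of $P$, in classes of degree one over $S^2$, with both constraints in fibres. It is an isomorphism. This was proved in \cite{Sei97,LMP99} under semipositivity assumptions, and by McDuff \cite{McD00} in general. We use the following well-known consequence.

\begin{thm}\label{thm:seidel}
Let $W\to\PP^1$ be a smooth family. Every point of $W$ lies on a connected curve which is the union of a section and of rational curves contained in fibres.
\end{thm}

\begin{proof}
A K\"ahler form on $W$ makes $W\to\PP^1$ a Hamiltonian fibration. Seidel's map does not kill the class of a point. So some genus zero invariant of $W$, in a class of degree one over $\PP^1$ and with a point constraint, is nonzero. Hence a holomorphic stable map of genus zero in this class passes through any given point. Exactly one of its components is not vertical, and that component is a section.
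\end{proof}

\section{Some Properties of Rational Quotients in Families}

\subsection{Invariance of Plurigenera}

Let $X\to B$ be a smooth family over a curve, and fix $0\in B$. Let $q:X\rat R$ be a relative rational quotient, and put $r=\dim R-1$. We compare $R(X_0)$ with the general fibre $R_b$ in both directions.

\begin{lem}\label{lem:upper}
We have $\dim R(X_0)\geq r$. If equality holds, then $P_m(R_b)\leq P_m(R(X_0))$ for general $b$.
\end{lem}

\begin{proof}
Let $\mathcal L\subset\Omega^r_{X/B}$ be the saturated subsheaf of rank one which is generically equal to $q^*\Omega^r_{R/B}$. It is a line bundle, and a subbundle outside a set of codimension two in $X$. So its restriction $\mathcal L_0\to\Omega^r_{X_0}$ is nonzero.

For general $b$, the pullback of $K_{R_b}$ embeds in $\mathcal L_b$ on a large open subset of $X_b$. Thus $\mathcal L_b$ is psef and $h^0(X_b,m\mathcal L_b)\geq P_m(R_b)$. By semicontinuity,
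\[
h^0(X_0,m\mathcal L_0)\geq P_m(R_b).
\]
Semicontinuity applied to the multiples of $k\mathcal L+A$, with $A$ relatively ample and $k\geq1$, also shows that $\mathcal L_0$ is psef. Both claims now follow from Proposition \ref{prop:descent}, applied to $\mathcal L_0$.
\end{proof}

\begin{lem}\label{lem:lower}
For a suitable smooth model $R$, some irreducible component $P$ of $R_0$ admits a dominant rational map $P\rat R(X_0)$.
\end{lem}

\begin{proof}
By flattening, we can choose $R$ smooth and a projective birational morphism $\widehat X\to X$, with $\widehat X$ integral, such that $\widehat X\to R$ is flat with RC general fibre. All fibres $\widehat X_\rho$ are then RCC. Let $X_0'\subset\widehat X$ be the strict transform of $X_0$. Since $\widehat X\to R$ is equidimensional, the image $P$ of $X_0'$ is a component of $R_0$.

For very general $\rho\in P$, the image of $\widehat X_\rho$ in $X_0$ is RCC and contains a very general point. By Lemma \ref{lem:chains}, it is contracted by the rational quotient of $X_0$. So this quotient factors through $X_0\rat P$.
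\end{proof}

\begin{thm}\label{thm:plurigenera}
Let $X\to B$ be a smooth family. Then $\dim R(X_b)$ and $P_m(R(X_b))$, for every $m\geq1$, do not depend on $b\in B$.
\end{thm}

\begin{proof}
We may assume that $B$ is a curve, and compare a given point $0$ with a general point $b$. The two lemmas give $r\leq\dim R(X_0)\leq\dim P=r$. This recovers the constancy of the dimension, which is classical, and shows that $P\rat R(X_0)$ is generically finite.

Takayama \cite[Theorem 1.2]{Tak07} proved that, for a fibration over a curve, the sum of the $m$-th plurigenera of the components of a fibre is at most the $m$-th plurigenus of the general fibre. Together with Lemma \ref{lem:upper}, this gives
\[
P_m(R_b)\leq P_m(R(X_0))\leq P_m(P)\leq P_m(R_b).\qedhere
\]
\end{proof}

\subsection{Hyperbolicity of the Base}

\begin{thm}\label{thm:viehweg}
Let $U\to V$ be a smooth family with $\dim V>0$, and let $U\rat R\to V$ be its relative rational quotient. Assume that $R\to V$ has maximal variation and that its geometric generic fibre has a good minimal model. Then $V$ is of log general type.
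\end{thm}

\begin{proof}
Write $V=Y\setminus D$, with $Y$ a projective manifold of dimension $d$ and $D$ a simple normal crossing divisor. Fix an ample line bundle $A$ on $Y$, and put $\Omega=\Omega^1_Y(\log D)$. Below, $Y_0\subset Y$ is a large open set, which we shrink finitely many times.

\smallskip
\noindent\emph{Step 1. A line bundle of relative forms.}
Compactify $R$ and apply Theorem \ref{thm:product} with $M=A+D$. We obtain $s$, $m$ and $g:R'\to Y$. Put $r=\dim R'-d$. The $s$-fold fibre product of $U$ over $V$ is smooth over $V$. Compactify it to $f:X\to Y$, where $X$ is a projective manifold and $\Delta=f^{-1}(D)$ has simple normal crossings. We may assume that $f$ is log smooth over $Y_0$. There is a dominant rational map $q:X\rat R'$ over $Y$.

The map $q$ is defined on a large open set. So $q^*K_{R'}$ extends to a line bundle on $X$, with an injection into $\Omega^{d+r}_X\subset\Omega_X^{d+r}(\log\Delta)$. Over $Y_0$, the last step of the filtration of the latter bundle is the subbundle
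\[
f^*(K_Y+D)\otimes\Omega^r_{X/Y}(\log).
\]
It contains $q^*K_{R'}$ generically, hence everywhere. Put $L=q^*K_{R'}-f^*(K_Y+D)$. Over $Y_0$ we obtain an injection
\[
\ell:L\to\Omega^r_{X/Y}(\log),
\]
and a nonzero section $u$ of $m(L-f^*A)$. No smoothness of $g$ over $V$ has been used.

\smallskip
\noindent\emph{Step 2. The Viehweg--Zuo construction.}
Let $\psi:Z\to X$ be a generically finite morphism from a projective manifold, obtained by adjoining an $m$-th root of $u$ to the function field. Put $h=f\circ\psi$. Over $Y_0$ the root is a nonzero regular morphism
\[
\psi^*(f^*A\otimes L^{-1})\to\OO_Z.
\]
Choose a reduced divisor $D'\supset D$ outside which $h$ is smooth. After blowing up $Z$ and shrinking $Y_0$, the map $h$ is log smooth over $Y_0$ with respect to $D'$. Let $(E^{p,j},\theta)$ be as in Theorem \ref{thm:kernel}, and put
\[
F^{p,j}=R^jf_*\bigl(\Omega^p_{X/Y}(\log)\otimes L^{-1}\bigr).
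\]
The sequences \eqref{eq:koszul} for $f$, twisted by $L^{-1}$, give connecting maps $\tau:F^{p,j}\to F^{p-1,j+1}\otimes\Omega$. Pullback of forms by $\psi$, followed by multiplication by the root of $u$, maps the sequences for $f$, twisted by $f^*A\otimes L^{-1}$, to the sequences for $h$. We therefore obtain morphisms
\[
\rho:A\otimes F^{p,j}\to E^{p,j},\qquad \theta\circ\rho=(\rho\otimes\iota)\circ(\mathrm{id}_A\otimes\tau),
\]
where $\iota$ is the inclusion of $\Omega$ in $\Omega^1_Y(\log D')$.

\smallskip
\noindent\emph{Step 3. A big subsheaf.}
View $\ell$ as a section of $F^{r,0}$. Applying $\rho$ to $\tau^j(\ell)$ gives morphisms
\[
u_j:A\to E^{r-j,j}\otimes\Omega^{\otimes j}.
\]
We have $u_0\neq0$, because $\psi$ is generically \'etale, and $u_{r+1}=0$. Choose $k$ with $u_k\neq0$ and $u_{k+1}=0$. Let $N$ be the image of the induced map $A\otimes(\Omega^\vee)^{\otimes k}\to E^{r-k,k}$, and let $e>0$ be its rank. By Step 2, $\theta(N)=0$. So $-\det N$ is psef by Theorem \ref{thm:kernel}, and $eA-\det N$ is big.

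Taking $e$-th exterior powers gives a nonzero morphism
\[
eA-\det N\to\Omega^{\otimes ke}
\]
on $Y_0$, hence on $Y$. A big line bundle does not embed in $\OO_Y$, so $k>0$. Theorem \ref{thm:CP} shows that $K_Y+D$ is big.
\end{proof}

\section{Smooth Fibrations over Rationally Connected Bases}

\subsection{Descent along Sections}

In the next proposition, the fibration need not be smooth.

\begin{prop}\label{prop:sections}
Let $\pi:R\to\PP^1$ be a fibration from a projective manifold, with non-uniruled general fibre. If a section of $\pi$ passes through a very general point of $R$, then $R$ is birational over $\PP^1$ to $T\times\PP^1$, for a projective manifold $T$.
\end{prop}

\begin{proof}
Put $r=\dim R-1$, which we may assume to be positive. By Theorem \ref{thm:relpsef}, the bundle $K_{R/\PP^1}$ has a singular metric $h$ with plurisubharmonic local weights $\varphi$. Let $\Sigma=\{\varphi=-\infty\}$, a set of measure zero.

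\smallskip
\noindent\emph{Step 1. The space of sections.}
The scheme of sections has countably many components, so the sections in one of them sweep out a dense subset of $R$. Let $\sigma$ be a general member of this component. By generic smoothness, its normal bundle $N_\sigma$ is generically generated by global sections, so it has no negative summand. On the other hand,
\[
\deg N_\sigma=-K_{R/\PP^1}\cdot\sigma\leq0,
\]
because $K_{R/\PP^1}$ is psef. Hence $N_\sigma\simeq\OO^{\oplus r}$. The members with trivial normal bundle form a smooth irreducible variety $T^\circ$ of dimension $r$, and the evaluation map
\[
e:T^\circ\times\PP^1\to R
\]
is \'etale. Let $k$ be its degree. We must show that $k=1$.

\smallskip
\noindent\emph{Step 2. Descent of the metric.}
Since $e$ is an \'etale map over $\PP^1$, we have $e^*K_{R/\PP^1}=\mathrm{pr}_1^*K_{T^\circ}$. In a local frame of $K_{T^\circ}$ over an open set $\mathcal U$, the weight of $e^*h$ is plurisubharmonic on $\mathcal U\times\PP^1$. It is therefore constant along $\PP^1$. So $e^*h$ is the pullback of a metric on $K_{T^\circ}$. In particular,
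\begin{equation}\label{eq:avoid}
\text{almost every }\sigma\in T^\circ\text{ is disjoint from }\Sigma.
\end{equation}

Let $\omega_0$ be a K\"ahler form of area one on $\PP^1$. As $K_R=K_{R/\PP^1}+\pi^*K_{\PP^1}$, the metric $h$ and the form $\omega_0$ define a measure $\mu$ on $R$. Locally, $\mu$ is $e^{\varphi}$ times a smooth positive volume form. Since $\varphi$ is locally bounded above, $\mu(R)<\infty$. The descent of $h$ means that
\[
e^*\mu=\mu_T\otimes\omega_0
\]
for a measure $\mu_T$ on $T^\circ$. Its total mass is $k\mu(R)$.

\smallskip
\noindent\emph{Step 3. The mean direction.}
Over a dense Zariski open set $R^\circ\subset R$, the map $e$ is a finite \'etale cover. The differentials of the $k$ sections through $x\in R^\circ$ are right inverses
\[
v_1(x),\dots,v_k(x):T_{\pi(x)}\PP^1\to T_xR
\]
of $d\pi_x$. Their mean $v=\frac1k\sum v_i$ is a rational section of $T_R\otimes\pi^*\Omega^1_{\PP^1}$.

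Fix a K\"ahler form $\omega$ on $R$, and take norms such that $\sigma^*\omega=|d\sigma|^2\omega_0$. All sections in $T^\circ$ have the same area $a$. By convexity and Step 2,
\begin{equation}\label{eq:L2}
\int_{R^\circ}|v|^2\,d\mu\leq\frac1k\int_{R^\circ}\sum_i|v_i|^2\,d\mu
=\frac1k\int_{T^\circ}\Bigl(\int_{\PP^1}\sigma^*\omega\Bigr)d\mu_T(\sigma)=a\,\mu(R)<\infty.
\end{equation}

\smallskip
\noindent\emph{Step 4. The polar divisor.}
Let $E$ be a prime divisor along which $v$ has a pole. We claim that $E\subset\Sigma$. Near a general point of $E$, choose coordinates $(z_1,z')$ with $E=\{z_1=0\}$ and $|v|^2\geq c|z_1|^{-2}$ for some $c>0$. By \eqref{eq:L2}, the function $|z_1|^{-2}e^\varphi$ is integrable there. The submean inequality for $e^\varphi$ gives
\[
\int_{|z_1|<\varepsilon}\frac{e^{\varphi(z_1,z')}}{|z_1|^2}\,d\lambda(z_1)\geq 2\pi\,e^{\varphi(0,z')}\int_0^\varepsilon\frac{d\varrho}{\varrho}
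\]
whenever $\varphi(0,z')>-\infty$, and the right side is then infinite. So $\varphi(0,z')=-\infty$ for almost every $z'$. The weights of $h$, pulled back to a resolution of $E$, are thus $-\infty$ on a set of positive measure, hence everywhere. This proves the claim.

By \eqref{eq:avoid}, almost every $\sigma\in T^\circ$ avoids the poles of $v$. For such a section, $\sigma^*v-d\sigma$ is holomorphic on $\PP^1$ and takes values in $\ker d\pi\simeq N_\sigma$. It lies in
\[
H^0(\PP^1,N_\sigma\otimes\Omega^1_{\PP^1})=H^0(\PP^1,\OO(-2))^{\oplus r}=0.
\]
By continuity, $v_1=\dots=v_k=v$ on $R^\circ$. The $k$ sections through a point of $R^\circ$ therefore solve the same differential equation with the same initial value, so they coincide. Hence $k=1$, and we take for $T$ a smooth compactification of $T^\circ$.
\end{proof}

\subsection{Families over the Projective Line}

\begin{thm}\label{thm:line}
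Let $\pi:W\to\PP^1$ be a smooth family, and let $\phi:W\rat T$ be a rational quotient. Then the general fibre of $\phi$ maps onto $\PP^1$ with connected fibres. For every $t\in\PP^1$, the restriction $\phi|_{W_t}$ is a rational quotient of $W_t$.
\end{thm}

\begin{proof}
Let $q:W\rat R$ be a relative rational quotient over $\PP^1$. Take a very general point $w\in W$, and put $t=\pi(w)$. Then $q(w)$ lies on no rational curve of $R_t$. By Theorem \ref{thm:seidel}, there are a section $\sigma$ and an RCC set $C\subset W_t$ containing $w$ and $\sigma(t)$. By Lemma \ref{lem:chains}, $q[C]$ is an RCC subset of $R_t$, so it equals $\{q(w)\}$. A lift of $\sigma$ to the graph of $q$ therefore gives a section of $R\to\PP^1$ through $q(w)$.

By Proposition \ref{prop:sections}, $R$ is birational over $\PP^1$ to $T'\times\PP^1$. Here $T'$ is birational to a general fibre of $R$, so it is not uniruled. The general fibre of $W\rat T'$ maps onto $\PP^1$ with RC general fibre, so it is RC by \cite{GHS03}. Thus $W\rat T'$ is a rational quotient, and by uniqueness we may assume that it is $\phi$.

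Choose a dense open set $T^\circ\subset T$ over which $\phi$ is smooth and proper, and such that every fibre $P$ over $T^\circ$ maps onto $\PP^1$ with RC general fibre. All fibres $P\cap W_t$ are then connected and RCC. For fixed $t$, they are the fibres of the proper surjection $W_t\cap\phi^{-1}(T^\circ)\to T^\circ$. By generic smoothness the general one is smooth, hence RC. As $T$ is not uniruled, $\phi|_{W_t}$ is a rational quotient.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{thm}\label{thm:main}
Let $f:X\to Y$ be a smooth fibration between projective manifolds, with $Y$ rationally connected. Let $\Phi:X\rat Q$ be a rational quotient. Then, for every fibre $F$ of $f$, the map $\Phi$ is defined at the general point of $F$, and $\Phi|_F$ is a rational quotient of $F$.
\end{thm}

\begin{proof}
Let $X^\circ\to Q^\circ$ be a restriction of $\Phi$ which is smooth and proper with RC fibres $G_z$, $z\in Q^\circ$. For a morphism $c:\PP^1\to Y$, put $W^c=X\times_Y\PP^1$. This is a smooth family over $\PP^1$.

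\smallskip
\noindent\emph{Step 1. The map $X^\circ\to Q^\circ\times Y$ is surjective.}
Let $z$ be very general, and take $x\in G_z$ and $y\in Y$. Choose $c$ through $f(x)$ and $y$. By Theorem \ref{thm:seidel} for $W^c$, a chain of rational curves joins $x$ to $X_y$. This chain lies in $G_z$, so $G_z$ meets $X_y$. The map $X^\circ\to Q^\circ\times Y$ is thus dominant, and it is proper.

Fix a fibre $F$ and a rational quotient $q:F\rat T$. By what we have just shown, $F$ meets $X^\circ$ and $\Phi|_F$ is dominant. So $\Phi|_F=\beta\circ q$ for a dominant map $\beta:T\rat Q$. We have to show that $\beta$ is birational.

\smallskip
\noindent\emph{Step 2. The map $\beta$ is generically finite.}
Let $a:X\to A$ be the Albanese map, and write $a|_F=a_T\circ q$ with $a_T:T\to A$. Since $Y$ is simply connected, the invariant cycle theorem \cite{Del71} shows that every holomorphic $1$-form on $F$ extends to $X$. Hence every holomorphic $1$-form on $T$ comes from $A$. By Lemma \ref{lem:countable}, the group
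\[
\Gamma=\{g\in\Bir(T):a_T\circ g=a_T\}
\]
is countable. We can therefore choose $x\in F\cap X^\circ$ such that:
\begin{itemize}
\item $q$ is defined at $x$, and $\rho=q(x)$ lies on no rational curve of $T$;
\item for each $g\in\Gamma$, the fibre of $g\circ q$ over $\rho$, taken in the domain of definition of this map, has dimension at most $\dim F-\dim T$.
\end{itemize}
Let $G$ be the fibre of $\Phi$ through $x$, and let $x'\in G\cap F$. Choose $\gamma:\PP^1\to G$ with $\gamma(0)=x$ and $\gamma(\infty)=x'$, and put $W=W^{f\circ\gamma}$. Both $W_0$ and $W_\infty$ are identified with $F$, and $\gamma$ defines a section of $W$ from $x\in W_0$ to $x'\in W_\infty$.

By Theorem \ref{thm:line}, there is a rational quotient $\phi:W\rat T$ with
\[
\phi|_{W_0}=q,\qquad\phi|_{W_\infty}=g\circ q,
\]
for some $g\in\Bir(T)$. The composite $W\to X\to A$ factors through $\phi$. Restricting to $W_0$, we see that it equals $a_T\circ\phi$. Restricting to $W_\infty$ then gives $g\in\Gamma$. The total transform of the section under $\phi$ contains $\rho$. By Lemma \ref{lem:chains}, $\phi$ is defined along the section and maps it to $\rho$. In particular, $g\circ q$ is defined at $x'$, with value $\rho$.

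So $G\cap F$ is covered by countably many constructible sets of dimension at most $\dim F-\dim T$. It is also a fibre of $F\cap X^\circ\to Q^\circ$. Hence
\[
\dim F-\dim Q\leq\dim(G\cap F)\leq\dim F-\dim T,
\]
and $\beta$ is generically finite.

\smallskip
\noindent\emph{Step 3. The map $\beta$ has degree one.}
Consider the Stein factorization
\[
X^\circ\to Z\xrightarrow{\ \lambda\ }Q^\circ\times Y,
\]
and put $n=\deg\lambda$. The points of $\lambda^{-1}(z,y)$ are the connected components of $G_z\cap X_y$.

We claim that, for each $c:\PP^1\to Y$ and general $z$, the cardinality of $\lambda^{-1}(z,c(t))$ does not depend on $t$. Indeed, the dominant map $W^c\rat Q$ factors through a rational quotient $\phi$ of $W^c$. By Theorem \ref{thm:line} and Step 2, the induced map $R(W^c)\rat Q$ is generically finite. Both $\phi$ and $W^c\rat Q$ are proper over dense open sets. So, for general $z$, the fibre $G_z\times_Y\PP^1$ is a disjoint union of general fibres of $\phi$. Each of these maps onto $\PP^1$ with connected fibres, by Theorem \ref{thm:line}. This proves the claim.

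Since $Z$ is normal and $Q^\circ\times Y$ is smooth, the branch locus $\mathcal B$ of $\lambda$ is a divisor. It is the set of points with fewer than $n$ preimages. Suppose that $\mathcal B$ dominates $Q^\circ$. Choose $z_1$ such that $\mathcal B_{z_1}$ is a nonempty proper subset of $Y$, and choose $c$ through a point of $\mathcal B_{z_1}$ and a point outside it. Then $\mathcal B$ has positive degree on the curve $\{z_1\}\times c$, hence on $\{z\}\times c$ for every $z\in Q^\circ$. For general $z$, this curve meets $\mathcal B$ without being contained in it. This contradicts the claim.

So, for general $z$, the map $\lambda$ is \'etale over $\{z\}\times Y$. The preimage of this set is connected, being the image of $G_z$. As $Y$ is simply connected, $n=1$, and $\lambda$ is an isomorphism. The general fibre of $\Phi|_F$ is therefore connected. It is also smooth, hence irreducible, and so $\beta$ is birational.
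\end{proof}

\begin{cor}\label{cor:additivity}
For every smooth fibration $f:X\to Y$ between projective manifolds, and every fibre $F$,
\[
\dim R(X)=\dim R(Y)+\dim R(F).
\]
In particular, $X$ is rationally connected if and only if $Y$ and $F$ are.
\end{cor}

\begin{proof}
Let $Y^\circ\to S^\circ$ be a smooth proper restriction of the rational quotient of $Y$, with RC fibres $Y_s$. Let $R\to S^\circ$ be the relative rational quotient of $f^{-1}(Y^\circ)\to S^\circ$. Its base and general fibre are not uniruled, so neither is $R$. Hence $R$ is birational to $R(X)$. By Theorem \ref{thm:main} for $f^{-1}(Y_s)\to Y_s$, the general fibre $R_s$ is birational to $R(X_y)$ for $y\in Y_s$. Its dimension is $\dim R(F)$, by Theorem \ref{thm:plurigenera}.
\end{proof}

\subsection{Regular Foliations}

A regular foliation with algebraic leaves has compact leaves with finite holonomy; see \cite[Section 2]{HV10}. The following theorem therefore answers Question \ref{question}.

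\begin{thm}\label{thm:touzet}
Let $\mathcal F$ be a regular foliation on a rationally connected projective manifold $X$. Assume that some leaf is compact with finite holonomy group. Then there is a smooth fibration $X\to Y$ onto a projective manifold whose fibres are the leaves of $\mathcal F$, and these fibres are rationally connected.
\end{thm}

\begin{proof}
\emph{Step 1. The holonomy groupoid.}
By Pereira's stability theorem \cite{Per01}, all leaves are compact with finite holonomy. Let $Z$ be a leaf and $\Gamma$ its holonomy group. By Reeb stability \cite[Section 2]{HV10}, $Z$ has a saturated neighbourhood of the form $\widetilde U/\Gamma$. Here $\Gamma$ acts freely on $\widetilde U$, and there is an equivariant proper submersion $\widetilde U\to\mathbb B$ onto a ball on which $\Gamma$ acts faithfully. Its fibres are the leaves of the lifted foliation.

It follows that the set of pairs of points lying on the same leaf is a closed analytic subset of $X\times X$. Its normalization $H$ is locally $(\widetilde U\times_{\mathbb B}\widetilde U)/\Gamma$. Thus $H$ is smooth, and it is projective because it is finite over $X\times X$. The two projections
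\[
s,t:H\to X
\]
are smooth fibrations. Their fibres over a point of $Z$ are isomorphic to the holonomy cover of $Z$. Fix a leaf $F$ with trivial holonomy. Then $s^{-1}(F)=t^{-1}(F)=F\times F$, and $s$ and $t$ restrict to the first and second projections.

\smallskip
\noindent\emph{Step 2. The leaf $F$ has no nonzero holomorphic $1$-form.}
Let $\alpha_2$ be a holomorphic $1$-form on $F$, which we identify with a fibre of $s$. Since $X$ is simply connected, $\alpha_2$ extends to a holomorphic form $\alpha$ on $H$ by \cite{Del71}. We can write
\[
\alpha|_{F\times F}=\mathrm{pr}_1^*\alpha_1+\mathrm{pr}_2^*\alpha_2.
\]
Let $\omega$ be a K\"ahler form on $X$, and put $p=\dim F$. The fibre integral $t_*(\alpha\wedge s^*\omega^p)$ is a closed $(1,0)$-form on $X$. It is holomorphic, hence zero because $X$ is RC. Its restriction to $F$ is $\bigl(\int_F\omega^p\bigr)\alpha_2$. So $\alpha_2=0$.

\smallskip
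\noindent\emph{Step 3. The leaves are rationally connected.}
Let $\Phi:H\rat Q$ and $q:F\rat T$ be rational quotients. Theorem \ref{thm:main}, applied to $s$, gives for every $x\in F$ a birational map $g_x:T\rat Q$ with
\[
\Phi|_{\{x\}\times F}=g_x\circ q.
\]
By Step 2 and Lemma \ref{lem:countable}, there are only countably many birational maps from $T$ to $Q$. So one of them, say $g$, equals $g_x$ for a Zariski dense set of points $x\in F$. Therefore $\Phi|_{F\times F}=g\circ q\circ\mathrm{pr}_2$, and $\Phi$ is constant on $F\times\{x'\}$ for general $x'$. By Theorem \ref{thm:main} applied to $t$, this restriction of $\Phi$ is also dominant. Hence $Q$ is a point, and all fibres of $s$ are RC.

In particular, the holonomy cover $\widetilde Z$ of any leaf $Z$ is RC. Then
\[
1=\chi(\OO_{\widetilde Z})=|\Gamma|\,\chi(\OO_Z),
\]
so $\Gamma$ is trivial. The space of leaves is therefore a compact complex manifold $Y$, and $X\to Y$ is a submersion with RC fibres. Finally, $Y$ has an injective holomorphic map to the Hilbert scheme of $X$, so it is projective.
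\end{proof}

We end with two examples showing that the hypotheses of Theorem \ref{thm:main} are needed.

\begin{ex}
Let $E$ be an elliptic curve, and let $X$ be the minimal resolution of the quotient of $E\times\PP^1$ by $(x,t)\mapsto(-x,-t)$. The surface $X$ is rational, since it is fibred in rational curves over $E/\{\pm1\}\simeq\PP^1$. The other projection $X\to\PP^1/\{\pm1\}$ is smooth outside two points, and its general fibre is $E$. So Theorem \ref{thm:main} fails if two singular fibres are allowed.
\end{ex}

\begin{ex}
The Hopf surface $(\mathbb C^2\setminus\{0\})/2^{\mathbb Z}$ is an elliptic fibre bundle over $\PP^1$, and it contains no rational curve. So Theorem \ref{thm:seidel} and the formula of Corollary \ref{cor:additivity} do not extend to arbitrary compact complex manifolds.
\end{ex}

\end{document}
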